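\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Range}{Range}

\begin{document}

\title[Signatures and Rho Invariants]{Signatures over Group $C^*$-algebras and the Homotopy Invariance of Rho Invariants}
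\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the signature of a nonsingular hermitian form over the group ring of a coarsely embeddable group lies in the range of the maximal Baum--Connes assembly map. This proves the conjectures of Weinberger and Mathai on the homotopy invariance of rho invariants for all torsion-free coarsely embeddable groups, and in particular for all torsion-free linear groups. The proof combines the Mishchenko--Fomenko index, hermitian $K$-theory, the $\gamma$-element of Tu, and a sequence of non-unitary Fredholm complexes obtained by sampling a random walk.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group and let $C^*\Gamma$ be its maximal $C^*$-algebra. An elliptic operator on a closed manifold over $B\Gamma$ has an index in $K_0(C^*\Gamma)$. The Mishchenko--Fomenko Index Theorem \cite{MF}, in its exact form \cite{Tr}, computes this index from the symbol. All such indices lie in the range of the assembly map
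\[
\mu:K_0^\Gamma(\underline E\Gamma)\to K_0(C^*\Gamma).
\]
Topology supplies a second kind of class. An invertible self-adjoint matrix $A$ over the group ring $\C\Gamma$ has positive and negative spectral projections $p_\pm(A)$ over $C^*\Gamma$, and hence a \emph{signature}
\[
\Sign(A)=[p_+(A)]-[p_-(A)]\in K_0(C^*\Gamma).
\]
Such matrices come from Poincar\'e complexes and from surgery problems. They have no symbol, and the index theorem does not apply to them.

Let $\cC$ be the class of countable groups which are direct limits, along arbitrary homomorphisms, of groups that embed coarsely in Hilbert space. It contains all exact groups, hence all linear groups \cite{GHW}, all groups of finite asymptotic dimension, and all subgroups of $\mathrm{Out}(F_n)$ \cite{BGH}. It also contains all direct limits of hyperbolic groups. We will prove (Theorem \ref{main}) that
\[
\Sign(A)\in\Range(\mu)\qquad\text{for all }\Gamma\in\cC\text{ and all }A=A^*\in GL_n(\C\Gamma).
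\]
The map $\mu$ itself is often not surjective for these groups. For example, it misses the Kazhdan projection of any nontrivial torsion-free group with property (T).

The main application is to secondary invariants. A closed oriented odd-dimensional manifold $M$ over $B\Gamma$ has an Atiyah--Patodi--Singer invariant $\rho_\alpha(M)$ for each finite-dimensional unitary representation $\alpha$ of $\Gamma$ \cite{APS}, and a Cheeger--Gromov invariant $\rho_{(2)}(M)$ \cite{CG}. These can distinguish homotopy equivalent manifolds when $\Gamma$ has torsion \cite{CW}. Weinberger \cite{We} conjectured for $\rho_\alpha$, and Mathai \cite{Ma} for $\rho_{(2)}$, that this never happens when $\Gamma$ is torsion-free. We will prove (Theorem \ref{rho}) that
\[
\rho_\alpha(M')=\rho_\alpha(M),\qquad \rho_{(2)}(M')=\rho_{(2)}(M)
\]
whenever $\Gamma\in\cC$ is torsion-free and $M'$ is oriented homotopy equivalent to $M$ over $B\Gamma$. Thus both conjectures hold in the generality in which Yu \cite{Yu} and Skandalis, Tu and Yu \cite{STY} established the Novikov conjecture. We do not settle them for arbitrary torsion-free groups.

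After Neumann's treatment of free abelian groups \cite{Ne}, the conjectures were obtained under either of two hypotheses. The first is that the $L$-theory assembly map is an isomorphism, as predicted by the Borel and Farrell--Jones conjectures; see Weinberger \cite{We} and Chang \cite{Ch}. This is known for many groups, among them the torsion-free hyperbolic and $\mathrm{CAT}(0)$ groups \cite{BL}. To our knowledge it is open for general linear groups, for groups of finite asymptotic dimension, and for subgroups of $\mathrm{Out}(F_n)$. The second is that the maximal assembly map is an isomorphism; see Keswani \cite{Ke1,Ke2}, Piazza and Schick \cite{PS}, and Higson and Roe \cite{HR}. This is ruled out by property (T). In both arguments surjectivity is essential, whereas coarse embeddability has been a source of injectivity theorems.

Our starting point is Higson's use of compact convex $\Gamma$-spaces \cite{Hi}. A coarsely embeddable group acts on such a space $X$ in such a way that Kasparov's element $\gamma$ becomes $1$ over $C(X)$. The difficulty is to return from $C(X)$ to $\C$. This cannot be done for arbitrary $K$-theory classes, but we show that it can be done for signatures. The reason is that an invertible matrix over $\C\Gamma$ stays invertible in representations which are far from unitary.

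In Section 2 we attach a Fredholm index to a hermitian form with an approximate Lagrangian. In Section 3 we build a resolution of the trivial representation from $N$ samples of one random walk path. The norms of the group elements on this resolution are bounded independently of $N$. In Section 4 we let $C(X)$ act through the average position of the samples, and show that it preserves a Lagrangian asymptotically as $N\to\infty$. The theorem on signatures is deduced in Section 5 and the theorem on rho invariants in Section 6. The formal properties of hermitian $K$-theory are collected in Appendix A.

Several ideas in the proof are borrowed. Signatures twisted by indefinite and by Fredholm representations go back to Lusztig \cite{Lus} and Mishchenko \cite{Mi2}, and their approximate versions to Hilsum and Skandalis \cite{HS}. Representations of exponential growth were used by Lafforgue \cite{La} to get around property (T). The passage from a complex $W$ to $W\otimes W^*$ is the device used by Bartels and L\"uck \cite{BL} for their $L$-theory transfer. The partition of unity in Section 4 is modelled on Kasparov's technical theorem \cite{Kas}.

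\section{The Index of an Almost Lagrangian}

Let $B$ be a unital $C^*$-algebra and $\cE$ a countably generated Hilbert $B$-module. Put $\cQ(\cE)=\cL(\cE)/\cK(\cE)$. We use the same letter for an operator and its class in $\cQ(\cE)$, and we write $p^\perp=1-p$.

Recall that an idempotent $x$ in a unital $C^*$-algebra has a \emph{range projection}. This is the unique projection $q$ with $qx=x$ and $xq=q$. It depends continuously on $x$, and $q^\perp$ is the range projection of $1-x^*$.

\begin{definition}
Let $T\in\cL(\cE)$ be self-adjoint and invertible. An \emph{almost Lagrangian} for $T$ is a projection $p\in\cQ(\cE)$ such that
\[
\|pTp\|\,\|T^{-1}\|<1\qquad\text{and}\qquad\|p^\perp T^{-1}p^\perp\|\,\|T\|<1 .
\]
\end{definition}

Given such a pair, put $G=|T|^{1/2}$, $J=T|T|^{-1}$ and $J_\pm=\frac12(1\pm J)$. Let $q$ be the range projection of $GpG^{-1}$, and let $F=2q-1$.

\begin{lemma}
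The element $J_-FJ_+$ is represented by a Fredholm operator $J_+\cE\to J_-\cE$.
\end{lemma}

\begin{proof}
We have $q=vv^*$ and $q^\perp=ww^*$ for the partial isometries
\[
v=Gp\,(p|T|p)^{-1/2},\qquad w=G^{-1}p^\perp(p^\perp|T|^{-1}p^\perp)^{-1/2},
\]
the inverses being taken in the corners. Since $GJG=T$ and $G^{-1}JG^{-1}=T^{-1}$, the hypothesis gives $\|qJq\|<1$ and $\|q^\perp Jq^\perp\|<1$. The part of $F$ which commutes with $J$ is
\[
\tfrac12(F+JFJ)=J(qJq-q^\perp Jq^\perp),
\]
so it has norm less than one. Since $F$ is unitary, the remaining part $J_-FJ_++J_+FJ_-$ is invertible in $\cQ(\cE)$.
\end{proof}

Let $\Ind(T,p)\in K_0(B)$ be the Mishchenko--Fomenko index of this operator.

\begin{lemma}\label{ind}
The index has the following properties.
\begin{enumerate}
\item It is additive for direct sums, and constant along norm-continuous paths of pairs $(T,p)$.
\item If $\cE=B^n$, then $\Ind(T,p)=\Sign(T)$.
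\item If $p$ lifts to a projection $P$ with $PTP=P^\perp TP^\perp=0$, then $\Ind(T,p)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Additivity is clear. Along a path, $J$ and $F$ vary continuously, and $J$ can be made constant by conjugating with a path of unitaries. This gives (1). In (2) the modules $J_\pm\cE$ are finitely generated and projective, so the index is $[J_+]-[J_-]$. In (3) the projection $P$ commutes with $G$. Thus $F$ lifts to the unitary $2P-1$, which anticommutes with $J$.
\end{proof}

\section{The Sampling Complex}

In this section and the next, $\Gamma$ is \emph{any} group with a finite symmetric generating set $\Sigma\ne\emptyset$. We write $e$ for its identity and $|g|$ for the word length. Fix an integer $N\ge1$, and define two probability distributions on $\{0,1,2,\dots\}$ by
\[
\nu(t)=\frac{N}{(N+t)(N+t+1)},\qquad \nu'=\tfrac12(1_{\{0\}}+\nu).
\]
Put $\kappa_R=\sum_{t>R}\nu(t)$. Since $\nu(s)\le4\nu(t)$ for $s\ge t/2$, we have
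\begin{equation}\label{tail}
\sum_{\substack{s+s'=t\\ s,s'>R}}\nu(s)\nu(s')\le8\kappa_R\,\nu(t).
\end{equation}
Taking $R=-1$ gives $\nu*\nu\le8\nu$. We therefore have
\begin{equation}\label{conv}
\nu*\nu'\le5\nu,\qquad \nu'*\nu'\le5\nu',\qquad \nu(t)\le(1+2/N)\,\nu(t+1),
\end{equation}
the last inequality being immediate from the definition.

Let $\Delta=\coprod_{n\ge0}\Gamma^{n+1}$. We call $(y_0,\dots,y_n)\in\Delta$ a \emph{cell} of degree $n$ with \emph{leading vertex} $y_0$. A \emph{path} is a sequence $Y=(Y_t)_{t\ge0}$ in $\Gamma$ with $Y_0=e$ and $Y_t^{-1}Y_{t+1}\in\Sigma$.

\begin{definition}
For a path $Y$, let $m_Y$ be the measure on $\Delta$ whose restriction to $\Gamma^{n+1}$ is the law of $(Y_{t_0},\dots,Y_{t_n})$. Here $t_0$ has law $\nu$, each increment $t_j-t_{j-1}$ has law $\nu'$, and these are independent. Let
\[
m=\mathbb E\,[\,m_Y\otimes\dots\otimes m_Y\,],\qquad V=\ell^2(\Delta^N,m),
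\]
where the expectation is over the simple random walk $Y$.
\end{definition}

Every point of $\Delta^N$ has positive mass. The space $V$ is graded by the degrees $(n_1,\dots,n_N)$ of the cells, and is $\Z/2$-graded by their sum. The $N$ cells are sampled from the same path, and this is the reason for the following uniform bound.

\begin{lemma}\label{growth}
Left translation of all vertices, $(\pi(g)u)(y)=u(g^{-1}y)$, defines a representation on $V$ with $\|\pi(g)\|^2\le(9|\Sigma|)^{|g|}$.
\end{lemma}

\begin{proof}
Let $s\in\Sigma$. The path $Y'=(e,sY_0,sY_1,\dots)$ has the law of the random walk conditioned on an event of probability $1/|\Sigma|$. Since $sY_t=Y'_{t+1}$, \eqref{conv} gives $s_*m_Y\le(1+2/N)m_{Y'}$. Hence $s_*m\le(1+2/N)^N|\Sigma|\,m\le9|\Sigma|\,m$.
\end{proof}

Consider the following operators on functions on $\Delta$. For $u$ of degree $n$, let
\begin{align*}
(\delta u)(y_0,\dots,y_{n+1})&=u(y_1,\dots,y_{n+1}),\\
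(\sigma u)(y_0,\dots,y_{n-1})&=u(e,y_0,\dots,y_{n-1}) &&(n\ge1),\\
(E_ju)(y_0,\dots,y_n)&=u(y_0,\dots,y_{j-1},y_{j-1},y_{j+1},\dots,y_n)&&(1\le j\le n).
\end{align*}
In positive degrees put $h=\sigma(1-E_1)$ and $r=0$. In degree zero put $h=0$, and let $ru$ be the constant function $u(e)$. For an operator $a$, let $|a|$ be the least constant such that $\|au\|_{\ell^2(m_Y)}\le|a|\,\|u\|_{\ell^2(m_Y)}$ for all $u$ and all paths $Y$.

\begin{lemma}\label{bounds}
We have $|\delta|^2\le5$, $|E_j|^2\le10$, $|\sigma|^2\le2(N+1)$ and $|r|^2\le N+1$. In particular, $|h|\le9\sqrt N$.
\end{lemma}

\begin{proof}
For $\delta$, note that $t_1$ has law $\nu*\nu'\le5\nu$. For $E_j$, the increment $t_{j+1}-t_{j-1}$, if there is one, has law $\nu'*\nu'\le5\nu'$, while the event $t_j=t_{j-1}$ has probability at least $\frac12$. For $\sigma$ and $r$, restrict the integral defining $\|u\|^2$ to the event $t_0=0$. This event has probability $1/(N+1)$, and on it $t_1$ has law $\nu'\ge\frac12\nu$.
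\end{proof}

Let $a_i$ denote the operator $a$ applied to the $i$-th cell. When $a$ is odd we include the sign $(-1)^{n_1+\dots+n_{i-1}}$, so that odd operators on different cells anticommute. By conditioning on $Y$ we see that $\|a_i\|\le|a|$ on $V$.

\begin{lemma}\label{square}
If $a$ is odd and $c_1,\dots,c_N$ are scalars, then
\[
\Big\|\sum_ic_ia_i\Big\|^2\le2\,|a|^2\sum_i|c_i|^2 .
\]
\end{lemma}

\begin{proof}
Put $b=\sum c_ia_i$ and fix $Y$. On the tensor product $\ell^2(m_Y)^{\otimes N}$, the adjoint of $a_i$ anticommutes with $a_j$ for $j\ne i$. So on that space
\[
b^*b+bb^*=\sum|c_i|^2(a_i^*a_i+a_ia_i^*).
\]
This bounds $\|bu\|^2$ for each $Y$. Now take the expectation.
\end{proof}

Let $V_i\subset V$ be the closed span of those functions of a single multidegree which are independent of some non-leading vertex of the $i$-th cell. Let $V'$ be the closure of $V_1+\dots+V_N$, and let $Q$ be the orthogonal projection with kernel $V'$. The \emph{sampling complex} is the Hilbert space
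\[
W=V/V'\cong QV.
\]
Bounded functions of the $N$ leading vertices preserve $V'$. They form a $*$-algebra, so they commute with $Q$.

\begin{lemma}\label{complex}
The operators $\pi(g)$, $\delta_i$, $h_i$ and $r_i$ descend to $W$. There $\delta_i$ commutes with $\pi(g)$, and
\[
\delta_i\delta_j+\delta_j\delta_i=0,\qquad
\delta_ih_j+h_j\delta_i=\begin{cases}1-r_i&i=j,\\0&i\ne j,\end{cases}
\qquad\delta_ir_i=r_i\delta_i=0.
\]
\end{lemma}

\begin{proof}
It suffices to consider one cell. Suppose $u$ is independent of $y_j$ with $j\ge1$. Then $\delta u$ is independent of $y_{j+1}$ and $ru=0$. The function $hu$ is zero if $j=1$, and is independent of $y_{j-1}$ if $j\ge2$. So the operators descend. For any $u$, both $\delta^2u$ and $\delta ru$ are independent of $y_1$, and $r\delta u=0$. Finally, for $u$ of degree $n$,
\begin{align*}
(h\delta u)(y_0,\dots,y_n)&=u(y_0,\dots,y_n)-u(e,y_1,\dots,y_n),\\
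(\delta hu)(y_0,\dots,y_n)&=u(e,y_1,\dots,y_n)-u(e,e,y_2,\dots,y_n)\qquad(n\ge1).
\end{align*}
The last term is independent of $y_1$.
\end{proof}

We will also need slowly varying cutoff functions.

\begin{lemma}\label{cutoff}
There are finitely supported functions $\chi^{(k)}:\Delta\to[0,1]$, $k\ge1$, eventually equal to $1$ at each cell, such that on $V$
\[
\|[\chi^{(k)}_i,x]\|\le2^{-k}
\]
for all $i$, whenever $x$ is $Q$, one of the $\delta_j$ or $h_j$, or $\pi(s)$ with $s\in\Sigma$.
\end{lemma}

\begin{proof}
Put $\theta(t)=\max(0,\min(1,2-t))$ and $\ell(y_0,\dots,y_n)=\max_j|y_j|$. Let $\psi=\theta(\ell/b)$, where $b$ is large. Then $\psi$ commutes with $\sigma$, and $\|[\psi_i,\pi(s)]\|\le\|\pi(s)\|/b$.

Each of $\delta$ and $E_j$ discards one vertex. For a cell sampled from a path, this changes $\ell$ by at most each of the time increments adjacent to that vertex, where $t_0$ counts as an increment. Split the integrals in the proof of Lemma \ref{bounds} according to whether one of these increments is at most $R$. By \eqref{tail},
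\[
|[\psi,a]|^2\le10(R/b)^2+8\kappa_R\qquad(a=\delta\text{ or }E_j).
\]
So $|[\psi,a]|\to0$ as $b\to\infty$ for $a=\delta$, $E_j$ and $h$.

Now put $\chi=\theta(n/c)\psi$, where $n$ is the degree. The first factor commutes with $\pi(s)$ and $E_j$, and its commutators with $\delta$ and $h$ tend to zero as $c\to\infty$. It remains to show that $\|[\chi_i,Q]\|\to0$ as $b\to\infty$ with $c$ fixed.

In degree $n\le2c$ put $P=(1-E_n)\cdots(1-E_1)$. The operator $1-E_j$ kills the functions independent of $y_j$, and preserves independence of $y_l$ for $l>j$. Hence, in these degrees, $P_i$ vanishes on $V_i$ and $1-P_i$ has range in $V_i$. In particular $P$ is idempotent. Define
\[
\chi'=\chi-P\chi(1-P)=\chi-[P,\chi](1-P)
\]
in degrees at most $2c$, and $\chi'=\chi=0$ in higher degrees. Then $\chi'_i$ preserves $V_i$, and it preserves $V_j$ for $j\ne i$ because it acts on the $i$-th cell only. So $Q\chi_i'Q^\perp=0$. As $b\to\infty$ we have $|\chi-\chi'|\to0$, and therefore $\|Q\chi_iQ^\perp\|\to0$. Since $\chi_i$ is self-adjoint, this is the required statement.
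\end{proof}

\section{The Hermitian Transfer}

Let $X$ be a compact convex subset of a locally convex space, on which $\Gamma$ acts by affine homeomorphisms. Fix a point $o\in X$.

Let $\cH$ be the space of Hilbert--Schmidt operators on $W$, with its $\Z/2$-grading. For homogeneous $\xi\in\cH$ and a homogeneous operator $a$ on $W$, put
\[
L(a)\xi=a\xi,\qquad R(a)\xi=(-1)^{\deg a\,\deg\xi}\,\xi a,\qquad\Pi(g)\xi=\pi(g)\xi\pi(g)^{-1}.
\]
By Lemma \ref{growth},
\begin{equation}\label{weight}
\|\Pi(g)\|\le\omega(g),\qquad\text{where }\omega(g)=(9|\Sigma|)^{|g|}.
\end{equation}

The space $W$ has a complex conjugation, which commutes with $\pi(g)$ and $\delta_i$. Let $\xi^t$ be the corresponding transpose and let $\epsilon$ be the grading operator of $W$. Define
\[
S\xi=\xi^t\epsilon\quad(\xi\text{ even}),\qquad S\xi=\sqrt{-1}\,\xi^t\epsilon\quad(\xi\text{ odd}).
\]
Then $S$ is a self-adjoint unitary. For real odd $a$ we have $R(a)^*=-R(a^*)$, and direct substitution gives
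\begin{equation}\label{dual}
\begin{gathered}
S\Pi(g)S=\Pi(g^{-1})^*,\\
SL(a)S=\sqrt{-1}\,R(a)^*,\qquad SR(a)S=\sqrt{-1}\,L(a)^*.
\end{gathered}
\end{equation}

Let $\cV$ be the space of Hilbert--Schmidt operators on $V$. It has an orthonormal basis indexed by $\Delta^N\times\Delta^N=\Delta^{2N}$, so bounded functions of $2N$ cells act on it diagonally. We regard $\cH$ as the range of the projection $L(Q)R(Q)$ on $\cV$.

\begin{definition}
For $f\in C(X)$, let $\varphi(f)$ be multiplication by
\[
f\Big(\frac1{2N}\sum_{j=1}^{2N}z_j\,o\Big),
\]
where $z_j\in\Gamma$ is the leading vertex of the $j$-th cell.
\end{definition}

This operator commutes with $L(Q)R(Q)$. So $\varphi$ is a unital $*$-representation of $C(X)$ on $\cH$. It commutes with $S$, because transposition exchanges the first $N$ cells with the last $N$. Since the action on $X$ is affine,
\[
\Pi(g)\varphi(f)\Pi(g)^{-1}=\varphi(g\cdot f).
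\]

For $1\le i\le N$ define operators on $\cH$ by
\begin{align*}
\mathsf d_i&=L(\delta_i),&\mathsf h_i&=L(h_i),&\mathsf r_i&=L(r_i),\\
\mathsf d_{N+i}&=-R(\delta_i),&\mathsf h_{N+i}&=R(h_i),&\mathsf r_{N+i}&=R(r_i).
\end{align*}
For odd $a$ and $b$ we have $L(a)R(b)=-R(b)L(a)$ and $R(a)R(b)=-R(ba)$. Hence these $2N$ triples again satisfy the relations of Lemma \ref{complex}, and each $\mathsf d_j$ commutes with $\Pi(g)$. Put $\partial=\sum_{j=1}^{2N}\mathsf d_j$.

\begin{lemma}\label{homology}
The range of $\partial$ is closed, and $\Ker(\partial)/\Range(\partial)$ is the one-dimensional trivial representation of $\Gamma$.
\end{lemma}

\begin{proof}
The operator $\sum_j\mathsf r_1\cdots\mathsf r_{j-1}\mathsf h_j$ is a chain homotopy between the identity and $\mathsf r_1\cdots\mathsf r_{2N}$. The latter is the map $\xi\mapsto r_0\xi r_0$, where $r_0=r_1\cdots r_N$ is a rank one idempotent onto the constant functions of degree zero. So the homology is one-dimensional and is spanned by $r_0$. The range of $\partial$ has finite codimension in $\Ker(\partial)$, and is therefore closed. Since $\pi(g)$ fixes the constants, $r_0\pi(g)r_0\pi(g)^{-1}r_0=r_0$.
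\end{proof}

We now deform $\partial$, modulo compact operators, until its range is nearly invariant under $\varphi$.

\begin{proposition}\label{lagr}
There is a norm-continuous path of projections $p_s$, $0\le s\le1$, in the Calkin algebra $\cQ(\cH)$ such that
\begin{enumerate}
\item $Sp_sS=p_s^\perp$;
\item $p_s^\perp\Pi(g)p_s=0$ for all $g\in\Gamma$;
\item $p_1$ is the class of the orthogonal projection onto $\Range(\partial)$;
\item $\|[p_0,\varphi(f)]\|\le200\,\|f\|/\sqrt N$ for every continuous real affine function $f$ on $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a partition of unity. The function $\lambda=1+\sum_k(1-\chi^{(k)})$ is finite on $\Delta$ and tends to infinity. Let $\lambda_j$ be its value on the $j$-th cell of $\Delta^{2N}$, and put
\[
\Lambda=\sum_{j=1}^{2N}\lambda_j,\qquad M_j=(\lambda_j/\Lambda)^{1/2}.
\]
Then $\Lambda^{-1}$ is a compact operator on $\cV$. Let $x$ be $L(a)$ or $R(a)$, where $a$ is one of the operators listed in Lemma \ref{cutoff}. The commutators $[\lambda_j,x]$ are given by norm-convergent series, and
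\[
[M_j^2,x]=\big([\lambda_j,x]-M_j^2[\Lambda,x]\big)\Lambda^{-1}.
\]
Indeed, this identity holds for the partial sums of $\lambda$ and passes to the strong limit. So $M_j^2$, and hence $M_j$, commutes with $x$ modulo compact operators.

In particular the $M_j$ compress to commuting positive elements of $\cQ(\cH)$, with $\sum M_j^2=1$. They commute with every $\mathsf d_l$, $\mathsf h_l$ and $\Pi(g)$, and with all bounded functions of the leading vertices. Conjugation by $S$ exchanges $M_i$ and $M_{N+i}$. Moreover $M_j\mathsf r_j=0$ in $\cQ(\cH)$. This is because $r=r\,1_{\{(e)\}}$, and $M_j$ is a constant multiple of $\Lambda^{-1/2}$ on the set where the $j$-th cell is $(e)$.

Working in $\cQ=\cQ(\cH)$, define
\[
D_s=\sum_j\big((1-s)M_j+s\big)\mathsf d_j,\qquad
H_s=\Big(1-s+s\sum_jM_j\Big)^{-1}\sum_jM_j\mathsf h_j .
\]
The inverse exists because $\sum M_j\ge\sum M_j^2=1$. Then
\[
D_s^2=0,\qquad D_sH_s+H_sD_s=1,
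\]
so $D_sH_s$ is idempotent. Let $p_s$ be its range projection. It is the unique projection with $p_s\cQ=D_s\cQ$. Since $D_1=\partial$ has closed range, this gives (3).

From $D_sp_s=0$ and $p_s^\perp H_sD_s=p_s^\perp$ we get $p_s^\perp\cQ=D_s^*\cQ$. By \eqref{dual} we have $SD_sS=-\sqrt{-1}\,D_s^*$, and (1) follows.

For any $x\in\cQ$, the relations $p_s=D_sH_sp_s$ and $p_s^\perp D_s=0$ give
\begin{equation}\label{key}
p_s^\perp xp_s=p_s^\perp[x,D_s]H_sp_s .
\end{equation}
Taking $x=\Pi(g)$ proves (2).

For (4), let $\tilde f$ be multiplication by $f(y_0o)$ on functions on $\Delta$. Since $f$ is affine,
\[
\varphi(f)=\frac1{2N}\sum_{i=1}^N\big(L(\tilde f_i)+R(\tilde f_i)\big).
\]
Put $a=[\tilde f,\delta]$, so that $|a|\le2\sqrt5\,\|f\|$. Then
\[
[\varphi(f),D_0]=\frac1{2N}\sum_{i=1}^N\big(M_iL(a_i)+M_{N+i}R(a_i)\big).
\]
The $M_j$ are central in the $C^*$-subalgebra of $\cQ$ which they generate together with the $L(a_i)$, $R(a_i)$ and $\mathsf h_j$. In an irreducible representation of this algebra they become scalars whose squares add up to one. So Lemma \ref{square}, applied separately to the left and right multiplications, gives
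\[
\|[\varphi(f),D_0]\|\le\frac{2\sqrt2\,|a|}{2N}\le\frac{7\|f\|}N,\qquad\|H_0\|\le2\sqrt2\,|h|\le26\sqrt N .
\]
Now (4) follows from \eqref{key}, since $\varphi(f)$ is self-adjoint.
\end{proof}

We indicate the dependence on $N$ by a superscript where necessary.

\begin{corollary}\label{asym}
For every $f\in C(X)$, $\displaystyle\lim_{N\to\infty}\|[p_0^N,\varphi^N(f)]\|=0$.
\end{corollary}

\begin{proof}
The functions with this property form a $C^*$-subalgebra of $C(X)$. It contains the continuous real affine functions, which separate points.
\end{proof}

For a $\Gamma$-$C^*$-algebra $B$, let $\cA(B)$ be the Banach $*$-algebra of formal sums $b=\sum b_gg$ with $b_g\in B$ and
\[
\|b\|=\sum_g\omega(g)\|b_g\|<\infty .
\]
It has the usual crossed product operations, and $\C\Gamma\subset\cA(\C)\subset C^*\Gamma$. By a \emph{form} over a unital $*$-algebra we mean an invertible self-adjoint matrix.

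\begin{theorem}[Transfer]\label{transfer}
Let $A_0$ and $A_1$ be $n\times n$ forms over $\cA(\C)$. If they are joined by a continuous path of forms $A_t$ over $\cA(C(X))$, then
\[
\Sign(A_0)=\Sign(A_1)\in K_0(C^*\Gamma).
\]
\end{theorem}

\begin{proof}
Define a homomorphism $\Phi=\Phi^N:\cA(C(X))\to\cL(\cH\otimes C^*\Gamma)$ by
\[
\Phi\Big(\sum b_gg\Big)=\sum\varphi(b_g)\Pi(g)\otimes g .
\]
It is contractive for every $N$ by \eqref{weight}, and $\Phi(b^*)=S\Phi(b)^*S$ by \eqref{dual}. Extend it to matrices, acting on $\cE=\cH\otimes(C^*\Gamma)^n$. Note that $\cQ(\cH)$ maps to $\cQ(\cE)$.

For a form $A$, the operator $T_A=S\Phi(A)$ is self-adjoint and invertible. By Proposition \ref{lagr}(1),
\begin{equation}\label{corners}
p_sT_Ap_s=S\,p_s^\perp\Phi(A)p_s,\qquad p_s^\perp T_A^{-1}p_s^\perp=p_s^\perp\Phi(A^{-1})p_s\,S .
\end{equation}
Proposition \ref{lagr}(2) gives
\[
\|p_0^\perp\Phi(b)p_0\|\le\sum_g\omega(g)\,\|p_0^\perp\varphi(b_g)p_0\| .
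\]
This tends to zero as $N\to\infty$, by Corollary \ref{asym} and dominated convergence. The convergence is uniform for $b$ in a compact set, since the maps $\Phi^N$ are contractive. The norms of $T_{A_t}^{\pm1}$ are bounded independently of $t$ and $N$. So we may fix $N$ such that $p_0$ is an almost Lagrangian for every $T_{A_t}$. By Lemma \ref{ind}(1),
\[
\Ind(T_{A_0},p_0)=\Ind(T_{A_1},p_0).
\]

It remains to compute $\Ind(T_A,p_0)$ for a form $A$ over $\cA(\C)$. In this case both expressions in \eqref{corners} vanish for all $s$. So we may replace $p_0$ by $p_1$. Decompose $\cH$ orthogonally as
\[
\cH=\Range(\partial)\oplus\cH_0\oplus\Range(\partial^*).
\]
By Lemma \ref{homology}, $\cH_0$ is a line. The operator $S$ exchanges the outer summands, and acts on $\cH_0$ by a sign $\eta=\pm1$.

With respect to this decomposition, $\Phi(A)$ and its inverse are upper triangular, and the middle diagonal entry of $\Phi(A)$ is $A$. Let $\Phi_0$ be the diagonal part of $\Phi(A)$. Then $S\Phi_0$ is the antidiagonal part of $T_A$, so it is self-adjoint. Hence
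\[
S\big((1-t)\Phi_0+t\,\Phi(A)\big),\qquad0\le t\le1,
\]
is a path of invertible self-adjoint operators. By triangularity, the two corners in \eqref{corners} vanish along it for $s=1$. Finally, $S\Phi_0$ is the direct sum of $\eta A$ and an off-diagonal operator on the outer summands. Lemma \ref{ind} now gives $\Ind(T_A,p_0)=\eta\Sign(A)$. The sign $\eta$ does not depend on $A$, and the theorem follows.
\end{proof}

\section{The Signature Theorem}

Coarse embeddability enters through the following known results.

\begin{theorem}[Skandalis--Tu--Yu, Tu]\label{tu}
Let $\Gamma$ be a countable group which embeds coarsely in Hilbert space.
\begin{enumerate}
\item There is a compact metrizable convex $\Gamma$-space $X$, with affine action, such that the identity of $C(X)$ factors in $KK^\Gamma$ through a separable proper $\Gamma$-$C^*$-algebra.
\item There is an element $\gamma\in KK^\Gamma(\C,\C)$ which factors through a separable proper $\Gamma$-$C^*$-algebra, and which satisfies $\gamma\otimes1_P=1_P$ for every separable proper $\Gamma$-$C^*$-algebra $P$.
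\end{enumerate}
\end{theorem}

In (1), $X$ is the space of probability measures on a compact metrizable $\Gamma$-space. It is chosen in \cite{STY} so that the groupoid $X\rtimes\Gamma$ acts properly on a continuous field of affine Hilbert spaces, and the factorization is then given by \cite{Tu1}. Part (2) is the main theorem of \cite{Tu2}.

\begin{theorem}[Signature Theorem]\label{main}
Let $\Gamma\in\cC$ and let $A$ be a form over $\C\Gamma$. Then $\Sign(A)$ lies in the range of
\[
\mu:K_0^\Gamma(\underline E\Gamma)\to K_0(C^*\Gamma).
\]
\end{theorem}

\begin{proof}
The equations $A=A^*$ and $AA^{-1}=A^{-1}A=1$ involve finitely many group elements and relations. So $A$ is the image of a form over a finitely generated subgroup of one of the groups in the direct system. The maximal assembly map is natural for all group homomorphisms \cite{MV}. We may therefore assume that $\Gamma$ is finitely generated and coarsely embeddable. Since $[1]\in\Range(\mu)$, we may also assume that $A$ has even size.

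Take $X$ and $\gamma$ from Theorem \ref{tu}, and let $\iota:\C\to C(X)$ be the unital inclusion. By (1), the class of $\iota$ factors through a proper algebra. By (2) and the commutativity of the exterior product,
\[
(1-\gamma)\otimes_{\C}[\iota]=0\in KK^\Gamma(\C,C(X)).
\]

Let $KH(B)$ be the group of stable homotopy classes of forms over $\cA(B)$, as defined in Appendix A. By Proposition \ref{kk}, $KH$ is a functor on the category $KK^\Gamma$. So the element $x=(1-\gamma)_*[A]\in KH(\C)$ satisfies $\iota_*x=0$. This means that $x$ is represented by a form over $\cA(\C)$ which is homotopic, over $\cA(C(X))$, to a scalar form of signature zero. By Theorem \ref{transfer}, $\Sign(x)=0$.

The signature commutes with the action of $KK^\Gamma$, again by Proposition \ref{kk}. We conclude that
\[
\Sign(A)=\gamma_*\Sign(A).
\]
The assembly map is natural for $KK^\Gamma$ and is an isomorphism for proper coefficients \cite{GHT,KS}. Since $\gamma$ factors through a proper algebra, the range of $\gamma_*$ is contained in the range of $\mu$.
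\end{proof}

The index theorem can now be applied to signatures. Let $\varepsilon:C^*\Gamma\to\C$ be the trivial representation.

\begin{corollary}\label{trace}
Let $\Gamma\in\cC$ be torsion-free and let $A$ be a form over $\C\Gamma$. Then for every tracial state $\tau$ on $C^*\Gamma$,
\[
\tau_*\Sign(A)=\sign\varepsilon(A)\in\Z .
\]
\end{corollary}

\begin{proof}
Here $K_0^\Gamma(\underline E\Gamma)=K_0(B\Gamma)$. By Theorem \ref{main} and the Baum--Douglas description of $K$-homology, $\Sign(A)$ is the index of a twisted Dirac operator on a closed $\mathrm{spin}^c$ manifold, with coefficients in the flat Mishchenko bundle. This bundle has Chern character $1$ with respect to every tracial state. So the Mishchenko--Fomenko Index Theorem gives the same value for $\tau$ as for $\varepsilon$; see \cite{Sc}.
\end{proof}

Let $Z$ be a finite oriented Poincar\'e complex of dimension $2k$ with a map to $B\Gamma$. Write $\sign_\alpha(Z)$ for its signature with coefficients in a finite-dimensional unitary representation $\alpha$, and $\sign_{(2)}(Z)$ for the $L^2$-signature of its $\Gamma$-covering.

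The chain complex of this covering over $\C\Gamma$ is algebraically cobordant to a nonsingular $(-1)^k$-hermitian form on a free module \cite{Mi1,Ran}. Multiplying by $\sqrt{-1}$ if $k$ is odd, we obtain a form $A_Z$. The numbers $\sign(Z)$, $\sign_\alpha(Z)$ and $\sign_{(2)}(Z)$ are the values on $\Sign(A_Z)$ of $\varepsilon$, of the character of $\alpha$, and of the canonical trace; for the last, see \cite{LS}. Thus Corollary \ref{trace} gives the following.

\begin{corollary}\label{poincare}
If $\Gamma\in\cC$ is torsion-free, then
\[
\sign_\alpha(Z)=\dim(\alpha)\sign(Z),\qquad\sign_{(2)}(Z)=\sign(Z).
\]
In particular, the signature is multiplicative in finite coverings of finite Poincar\'e complexes whose fundamental group is torsion-free and belongs to $\cC$.
\end{corollary}

L\"uck and Schick \cite{LS} proved this $L^2$-signature formula under either of the two isomorphism hypotheses discussed in the introduction.

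\section{The Homotopy Invariance of Rho Invariants}

Let $M$ be a closed oriented smooth manifold of odd dimension with a map $u:M\to B\Gamma$. Recall that
\[
\rho_\alpha(M)=\eta_\alpha(M)-\dim(\alpha)\,\eta(M),\qquad\rho_{(2)}(M)=\eta_{(2)}(M)-\eta(M).
\]
Here $\eta$, $\eta_\alpha$ and $\eta_{(2)}$ are the ordinary, twisted and $L^2$ eta invariants of the odd signature operator. The differences do not depend on the metric. The invariant $\rho_{(2)}$ vanishes unless $\dim M\equiv3\pmod4$.

We need two standard properties. First, if $M=\partial U$ over $B\Gamma$, then
\begin{equation}\label{aps}
\begin{aligned}
\rho_\alpha(M)&=\dim(\alpha)\sign(U)-\sign_\alpha(U),\\
\rho_{(2)}(M)&=\sign(U)-\sign_{(2)}(U);
\end{aligned}
\end{equation}
see \cite{APS,CG,Ram,LS}. Second, let $P$ be a closed oriented manifold of dimension divisible by four, and map $M\times P$ to $B\Gamma$ through $M$. Then the product formula for eta invariants gives, for either invariant,
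\begin{equation}\label{product}
\rho(M\times P)=\rho(M)\sign(P).
\end{equation}
The reduction of the next theorem to a statement about Poincar\'e complexes follows the idea of Weinberger \cite{We}.

\begin{theorem}[Homotopy Invariance]\label{rho}
Let $\Gamma\in\cC$ be torsion-free. Let $f:M'\to M$ be an orientation-preserving homotopy equivalence of closed oriented smooth manifolds of odd dimension. Let $u:M\to B\Gamma$ be any map, and give $M'$ the map $uf$. Then
\[
\rho_{(2)}(M')=\rho_{(2)}(M)\qquad\text{and}\qquad\rho_\alpha(M')=\rho_\alpha(M)
\]
for every finite-dimensional unitary representation $\alpha$ of $\Gamma$.
\end{theorem}

\begin{proof}
Consider the higher signature map on rational oriented bordism,
\[
\mathsf L:\Omega_*(B\Gamma)\otimes\Q\to H_*(B\Gamma;\Q),\qquad[M,u]\mapsto u_*\big(L(M)\cap[M]\big).
\]
Since $M$ is compact, $u$ factors up to homotopy through the classifying space of a coarsely embeddable group. The Novikov conjecture holds for that group \cite{STY}. Hence $\mathsf L([M]-[M'])=0$.

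Choose closed manifolds $K_i$ over $B\Gamma$ whose fundamental classes form a basis of $H_*(B\Gamma;\Q)$. They form a basis of $\Omega_*(B\Gamma)\otimes\Q$ as a module over $\Omega_*\otimes\Q$. So there is a finite expansion
\[
[M]-[M']=\sum_i[K_i]\,x_i,\qquad x_i\in\Omega_*\otimes\Q .
\]
The classes $\mathsf L[K_i]$ are linearly independent, and $\mathsf L([K_i]x_i)=\sign(x_i)\mathsf L[K_i]$. Therefore $\sign(x_i)=0$ for all $i$.

By a theorem of Kahn \cite{Kah}, the only rational linear combinations of Pontryagin numbers which are oriented homotopy invariants are the multiples of the signature. Equivalently, the kernel of the signature on $\Omega_{4j}\otimes\Q$ is spanned by differences of oriented homotopy equivalent manifolds. So there are an integer $l\ge1$ and oriented homotopy equivalences $P_i'\to P_i$ with $lx_i=[P_i']-[P_i]$. Put
\[
M_0=lM\amalg\coprod_iK_i\times P_i,\qquad M_1=lM'\amalg\coprod_iK_i\times P_i' .
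\]
These manifolds are rationally bordant over $B\Gamma$. After replacing both by a multiple, we may assume that there is a compact oriented manifold $U$ over $B\Gamma$ with $\partial U=M_0\amalg-M_1$.

There is also an oriented homotopy equivalence $M_1\to M_0$ over $B\Gamma$. Glue its mapping cylinder to $U$ along $M_0$ and $M_1$. The result is a finite oriented Poincar\'e complex $Z$ over $B\Gamma$, of even dimension. The intersection forms of the cylinder vanish for all coefficients. By Novikov additivity (for the $L^2$ case see \cite{COT,LS}), $Z$ and $U$ have the same ordinary, twisted and $L^2$-signatures.

Corollary \ref{poincare} and \eqref{aps} now give $\rho(M_0)=\rho(M_1)$ for either invariant. Since $\sign(P_i)=\sign(P_i')$, the product terms cancel by \eqref{product}. Hence $l\rho(M)=l\rho(M')$.
\end{proof}

The following consequence makes no assumption on the fundamental group.

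\begin{corollary}
Let $M$ be a closed connected oriented smooth manifold of odd dimension, and let $\alpha:\pi_1(M)\to U(n)$ have torsion-free image. Then $\rho_\alpha(M)$ is an oriented homotopy invariant.
\end{corollary}

\begin{proof}
The image $\Gamma$ of $\alpha$ is a countable linear group, so it embeds coarsely in Hilbert space \cite{GHW}. Apply Theorem \ref{rho} to the induced map $M\to B\Gamma$.
\end{proof}

\appendix
\section{Hermitian $K$-theory}

We use a version of Karoubi's topological hermitian $K$-theory \cite{Kar}. Let $\cA$ be a Banach $*$-algebra and let $\cA^+$ be obtained by adjoining a unit. Let $I_n$ be the $2n\times2n$ matrix $\operatorname{diag}(1,-1,\dots,1,-1)$. Denote by $\cF_n(\cA)$ the space of forms over $\cA^+$ which lie in $I_n+M_{2n}(\cA)$. If $\cA$ has a unit, then $\cA^+\cong\cA\oplus\C$, and $\cF_n(\cA)$ is identified with the space of all $2n\times2n$ forms over $\cA$.

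\begin{definition}
For a separable $\Gamma$-$C^*$-algebra $B$, put
\[
KH(B)=\varinjlim_n\pi_0\,\cF_n(\cA(B)),
\]
where $\cA(B)$ is the algebra of Section 4 and the connecting maps are $A\mapsto A\oplus I_1$.
\end{definition}

Direct sum makes $KH(B)$ an abelian monoid, by the usual rotation of blocks. It is a group. Indeed, the forms
\[
\begin{pmatrix}A\cos t&\sin t\\ \sin t&-A^{-1}\cos t\end{pmatrix},\qquad0\le t\le\pi/2,
\]
join $A\oplus-A^{-1}$ to a scalar matrix. Their scalar parts are self-adjoint unitaries of signature zero, so a path of scalar unitaries conjugates this path into $\cF_{2n}$.

Since $I_n$ has signature zero, the signature defines a natural homomorphism
\[
\Sign:KH(B)\to K_0(B\rtimes\Gamma),
\]
where the crossed product is the maximal one.

\begin{lemma}\label{congr}
Every path $A_t$ in $\cF_n(\cA)$ has the form $g_t^*A_0g_t$, where $g_t$ is a path of invertible elements of $1+M_{2n}(\cA)$ with $g_0=1$.
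\end{lemma}

\begin{proof}
By subdividing, we may assume that $x_t=A_0^{-1}A_t$ is close to $1$. Define $g_t=x_t^{1/2}$ by the binomial series. From $x_t^*A_0=A_0x_t$ we get $g_t^*A_0=A_0g_t$. Hence $g_t^*A_0g_t=A_t$.
\end{proof}

\begin{proposition}\label{kk}
The functor $KH$ extends to an additive functor on the category $KK^\Gamma$, and $\Sign$ is natural for $KK^\Gamma$-morphisms.
\end{proposition}

\begin{proof}
We use the universal property of $KK^\Gamma$ \cite{Th,Me}. It says that a homotopy invariant, split exact and stable functor from separable $\Gamma$-$C^*$-algebras to an additive category factors uniquely through $KK^\Gamma$. Here \emph{stable} means that the inclusion $B\otimes\cK(H)\to B\otimes\cK(H\oplus H')$ induces an isomorphism, for all separable unitary $\Gamma$-Hilbert spaces $H\ne0$ and $H'$.

Homotopy invariance of $KH$ is clear.

For split exactness, let $0\to B'\to B\to B''\to0$ have an equivariant splitting $s$. Applying $\cA$ gives a split exact sequence of Banach $*$-algebras. Suppose the image of $A\in\cF_n(\cA(B))$ is homotopic to $I_n$. Choose $g_t$ for this homotopy by Lemma \ref{congr}. Then $s(g_t)^*As(g_t)$ joins $A$ to an element of $\cF_n(\cA(B'))$. This is exactness in the middle.

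Suppose next that $A_t$ joins $A_0\in\cF_n(\cA(B'))$ to $I_n$ in $\cF_n(\cA(B))$. Write the image of $A_t$ over $B''$ as $g_t^*I_ng_t$. Then $g_1^*I_ng_1=I_n$, so $s(g_t^{-1})^*A_ts(g_t^{-1})$ joins $A_0$ to $I_n$ in $\cF_n(\cA(B'))$. This is injectivity on the left. Surjectivity on the right follows from the splitting.

For stability, let $U$ denote the representation on $H$. The map $\sum b_gg\mapsto\sum b_gU_g\,g$ is an isometric $*$-isomorphism from $\cA(B\otimes\cK(H))$ onto the corresponding algebra for the trivial action on $H$. It is compatible with the inclusions. So it suffices to treat a corner embedding $B\to B\otimes\cK(H)$ with trivial action on $H$.

If $H=\C^k$, a permutation of coordinates identifies $\cF_n(M_k(\cA(B)))$ with $\cF_{nk}(\cA(B))$, and the corner embedding becomes the connecting map. If $H$ is infinite-dimensional, the compressions to $\C^k\subset H$ converge to the identity uniformly on compact subsets of $\cA(B\otimes\cK(H))$. Since invertibility is an open condition, forms and paths of forms can be deformed into some $\cF_n(M_k(\cA(B)))$. This proves stability.

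The functor $B\mapsto K_0(B\rtimes\Gamma)$ has the same three properties, and its extension to $KK^\Gamma$ is Kasparov's descent. Apply the universal property to $\Sign$, regarded as a functor into the category of homomorphisms of abelian groups. This gives the naturality.
\end{proof}

\end{document}
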